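\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\sM}{\mathsf M}
\newcommand{\rb}{\mathsf b}
\newcommand{\Hac}{\mathcal H_{\rm ac}}
\newcommand{\Pac}{P_{\rm ac}}
\newcommand{\EC}{\mathrm{EC}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sgn}{sgn}
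\DeclareMathOperator*{\avg}{avg}
\title[Sharp thresholds for ballistic transport]{Sharp approximation thresholds for ballistic transport of limit-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how fast a limit-periodic potential on the line must be
approximated to force strong ballistic transport. For nested periods $p_n$,
it suffices that
$\|V-V_n\|_\infty=O(p_{n+1}^{-1/2}p_n^{-\beta}e^{-\omega_n})$, where
$\beta>1/2$, $\omega_n$ is nondecreasing, and $\sum\omega_n/p_n=\infty$.
The spectrum is then purely absolutely continuous, and every nonzero state in
$H^1\cap\Dom(X)$ has a nonzero asymptotic velocity. The best earlier
condition was $o(p_{n+1}^{-2}e^{-\eta p_n})$ with $\eta$ large.
Counterexamples show that the power $1/2$ of $p_{n+1}$, the critical value
$1/2$ of $\beta$, and the divergence condition are all sharp. As part of the
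proof, we show that every almost periodic Schr\"odinger operator on the line
has strong ballistic transport on its absolutely continuous subspace.
\end{abstract}
\maketitle

\section{Introduction}
A particle in a periodic potential has a nonzero asymptotic velocity
\cite{AK}. The same is true for limit-periodic operators that are
approximated at a sufficiently fast exponential rate. This was shown in
\cite{Fil,HGS} for Jacobi matrices and in \cite{Young,GS} in the continuum.
Gomez Solis \cite[Section 7]{GS} asks for the optimal approximation
conditions. We answer that question for the classes considered there, and we
locate the subexponential threshold beyond them.

The earlier proofs compare the evolutions of consecutive approximants. We
separate the problem into a dynamical part and a spectral part. The dynamical
part uses only almost periodicity and absolute continuity. The approximation
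rate enters only in the proof that the spectrum is purely absolutely
continuous.

\subsection{The approximation class and main result}
For bounded real $V$, let $H=H_V=-\partial_x^2+V$ on $L^2(\R)$. Let $X$ be
multiplication by $x$, and put
\[
 X_H(t)=e^{itH}Xe^{-itH},\qquad \mathcal D=H^1(\R)\cap\Dom(X).
\]

\begin{definition}
A \emph{nested approximation} of $V$ is a sequence of continuous real
$p_n$-periodic potentials $V_n$ with $p_{n+1}/p_n\in\{2,3,\dots\}$ and
\[
 d_n:=\|V-V_n\|_\infty\longrightarrow0.
\]
As in \cite{GS}, $H\in\EC(\eta,\alpha)$ means that
$p_{n+1}^\alpha e^{\eta p_n}d_n\to0$ for some nested approximation. We call
$H$ \emph{strongly ballistic} if $Q\psi=\lim_{t\to\infty}t^{-1}X_H(t)\psi$
exists in $L^2$ and is nonzero for every $\psi\in\mathcal D\setminus\{0\}$.
\end{definition}

\begin{theorem}[Strong ballistic transport]\label{thm:main}
Let $\beta>1/2$ and $0\le\omega_1\le\omega_2\le\cdots$. Suppose that $V$ has
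a nested approximation with
\begin{equation}\label{eq:H}
 d_n=O\bigl(p_{n+1}^{-1/2}p_n^{-\beta}e^{-\omega_n}\bigr)
\end{equation}
and
\begin{equation}\label{eq:div}
 \sum_n\omega_n/p_n=\infty.
\end{equation}
Then $H$ has purely absolutely continuous spectrum and is strongly ballistic.
\end{theorem}

For example, $d_n=O(p_{n+1}^{-1/2}e^{-p_n/n})$ suffices, whatever the size
of $V$.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $R>0$. In each of the following cases there is a potential with
$\|V\|_\infty\le R$ and a nested approximation satisfying the stated bound.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given positive functions $f$ and $\Omega$ with $f(t)\to\infty$ as
$t\to\infty$, the bound is
$d_n\le f(p_{n+1})\,p_{n+1}^{-1/2}e^{-\Omega(p_n)}$.
\item Given $\alpha<1$, the bound is $d_n\le p_{n+1}^{-\alpha}e^{-\omega_n}$
for some nondecreasing $\omega_n\ge0$ satisfying \eqref{eq:div}.
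\item Given $p_n=2^n$ and $\omega_n\ge0$ with $\sum\omega_n/p_n<\infty$, the
bound is $d_n=O(e^{-\omega_n})$.
\end{enumerate}
In \textup{(i)} and \textup{(ii)} the spectrum is purely singular, and there
are times $t_k\to\infty$ with $t_k^{-1}X_H(t_k)\psi\to0$ for all
$\psi\in\mathcal D$. In \textup{(iii)} $H$ has an exponentially decaying
eigenfunction.
\end{theorem}

By (i), no unbounded factor can be placed beside $p_{n+1}^{-1/2}$. By (ii),
Theorem~\ref{thm:main} fails for every $\beta<1/2$. By (iii), applied to
$\omega_n+n^2$, no power of the periods can replace \eqref{eq:div}.

\begin{corollary}\label{cor:class}
\textup{(a)} Let $\eta,\alpha\ge0$. Every operator in $\EC(\eta,\alpha)$ is
strongly ballistic if and only if $\eta>0$ and $\alpha\ge1/2$.

\textup{(b)} Let $\Omega\ge0$ be nondecreasing, with $\Omega(t)\ge2\log t$.
The condition $d_n=O(e^{-\Omega(p_{n+1})})$ implies strong ballistic
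transport if and only if $\int_1^\infty\Omega(t)t^{-2}\,dt=\infty$.

Both statements also hold with purely absolutely continuous spectrum in place
of strong ballistic transport.
\end{corollary}

\subsection{Almost periodic potentials and power-law rates}
Let $V$ be Bohr almost periodic. Write $N$ for the integrated density of
states, $\Hac$ for the absolutely continuous subspace, $\Pac$ for its
projection, and $\Sigma$ for an essential support of the absolutely
continuous spectrum. On $\Sigma$ put $v=1/(\pi N')$. The mean velocity up to
time $t$ is
\[
 Q_H(t)=\frac2t\int_0^te^{irH}(-i\partial_x)e^{-irH}\,dr .
\]

\begin{theorem}\label{thm:ap}
Let $V$ be Bohr almost periodic. Then $0<v<\infty$ a.e.\ on $\Sigma$. For
$\psi\in H^1\cap\Hac$ the limit $Q\psi=\lim_{t\to\infty}Q_H(t)\psi$ exists,
and $\|Q\psi\|=\|v(H)\psi\|$. For every $\psi\in\mathcal D$,
\begin{equation}\label{eq:lower}
 \liminf_{t\to\infty}t^{-1}\|X_H(t)\psi\|\ge\|v(H)\Pac\psi\|.
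\end{equation}
\end{theorem}

Some ballistic motion survives even without the exponential factor.

\begin{theorem}\label{thm:power}
Assume \eqref{eq:H} with $\beta>1/2$ and $\omega_n=0$. Then
$|[0,\Lambda]\setminus\Sigma|=O(\Lambda^{5/6})$ as $\Lambda\to\infty$, and
$\liminf t^{-1}\|X_H(t)\psi\|>0$ for every nonzero compactly supported
$\psi\in H^1$.
\end{theorem}

Thus $d_n=O(p_{n+1}^{-\alpha})$ guarantees absolutely continuous spectrum
when $\alpha>1$. By Theorem~\ref{thm:sharp}(ii), it does not when $\alpha<1$.

\subsection{Comparison with the preceding theorems}
Young \cite{Young} assumes $d_n=o(e^{-\eta p_{n+1}})$ with $\eta$ large.
Gomez Solis \cite[Theorem 1.2]{GS} assumes $H\in\EC(\eta,2)$ with
$\eta>7\sqrt{2\|V\|_\infty}$. Both treat weighted $H^2$ states. These lie in
$\mathcal D$, and they include the eigenfunction in
Theorem~\ref{thm:sharp}(iii). Purely absolutely continuous spectrum was known
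under the superexponential condition of Pastur and Tkachenko \cite{PT}. For
Jacobi matrices it was known when $d_n=o(p_{n+1}^{-3}e^{-\eta p_n})$ with
$\eta$ large \cite{GS2}.

Ballistic transport is expected to accompany absolutely continuous spectrum
in one dimension, but the available proofs depend on the model; see the
introduction of \cite{BDFY}. The results closest to Theorem~\ref{thm:ap}
concern discrete quasiperiodic operators. Kachkovskiy \cite{Kach} and
Ge--Kachkovskiy \cite{GK} find the speed $1/(\pi N')$ under reducibility
hypotheses. Zhang and Zhao \cite{ZZ} obtain ballistic transport exponents
from absolute continuity in the one-frequency case.

\subsection{Moment growth}
Let $\mu_\psi$ denote the spectral measure of $\psi$. For $r<4$ the two-sided
moment bounds of \cite{GS} become asymptotics.

\begin{corollary}\label{cor:mom}
Under the hypotheses of Theorem~\ref{thm:main}, let
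$0\ne\psi\in H^2\cap\Dom(X^2)$. For $0<r<4$,
\[
 t^{-r}\int|x|^r|e^{-itH}\psi|^2\,dx\longrightarrow
 \int v^r\,d\mu_\psi\in(0,\infty).
\]
For $r=4$ the left side eventually lies between two positive constants.
\end{corollary}

\subsection{The estimates and the proof}
The spectral argument combines two estimates. First, each approximant lowers
the growth rate of the transfer matrices on the spectrum by a multiple of
$\omega_n/p_n$. This uses the Cayley--Hamilton identity as in Gordon's lemma
\cite{Gor}. Under \eqref{eq:div} the initial rate is used up. Second, the cost
of enlarging the period is measured by the $L^2$ norm of $V_{n+1}-V_n$ over
one large cell, which explains the power $1/2$. This estimate is a
period-uniform version of the sum rule method of Deift--Killip \cite{DK} and
Killip \cite{Kil}.

Theorem~\ref{thm:ap} rests on reflectionlessness \cite{Kot,Rem}. We compute
the decay of Weyl solutions at energy $E+i\e$ over distances of order $1/\e$.
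This is the scale studied by Avila, Last and Simon \cite{ALS} for eigenvalue
spacing.

Examples (i) and (ii) use the weak-disorder expansion of Pastur and Figotin
\cite{PF}. Example (ii) also borrows Avila's idea \cite{Av} of joining
energy-shifted copies of a periodic block. Example (iii) is an explicit ground
state. On the lattice, limit-periodic operators with eigenvalues go back to
P\"oschel \cite{Pos}.

\subsection{Organization}
Section~\ref{sec:pre} collects standard facts and two lemmas on periodic
operators. Sections~\ref{sec:growth} and~\ref{sec:sum} contain the two
spectral estimates. Section~\ref{sec:vel} proves Theorem~\ref{thm:ap}, and
Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:power} and
the corollaries. The counterexamples are built in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}
Potentials are real and bounded by $R$, and periods are at least $1$. We put
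$J=[-\Lambda,\Lambda]$ with $\Lambda\ge1$. In
Sections~\ref{sec:pre}--\ref{sec:vel}, constants $C$ depend only on $R$ and
$\Lambda$.

\subsection{Dynamics and solutions}
We use the Radin--Simon estimates \cite{RS}, in the form of
\cite[Appendix B]{GS}:
\begin{gather}
 X_H(t)\psi=X\psi+tQ_H(t)\psi\quad(\psi\in\mathcal D),\qquad
 \|Q_H(t)\psi\|\le C\|\psi\|_{H^1}\quad(\psi\in H^1),\label{eq:heis}\\
 \|X^2e^{-itH}\psi\|\le C_\psi(1+t^2)\qquad(\psi\in H^2\cap\Dom(X^2)).
 \label{eq:four}
\end{gather}
For fixed $t$ and $\phi\in C_c^\infty$, the vector $Q_H(t)\phi$ depends
continuously on $V\in L^\infty$ \cite[Proposition 6.1]{GS}.

For a solution of $-u''+Vu=zu$, write $\bu=(u,u')^{\mathsf T}$. The transfer
matrix $T(z;y,x)$ maps $\bu(x)$ to $\bu(y)$. For $|z|\le\Lambda+1$,
\begin{equation}\label{eq:sob}
 |\bu(x)|^2\le C\int_x^{x+1}|u|^2 .
\end{equation}
The \emph{flux} of $u$ is $\im(\bar uu')$. It is constant when $z=E$ is real.
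If it equals $1$, then $(\re\bu,\im\bu)$ is a fundamental matrix of
determinant one, so
\begin{equation}\label{eq:Tu}
 \|T(E;y,x)\|\le|\bu(x)|\,|\bu(y)|.
\end{equation}
For $\im z=\e>0$, let $u_\pm$ be the solutions that are square integrable at
$\pm\infty$. The functions $m_\pm(x,z)=\pm u_\pm'/u_\pm$ and the diagonal
Green function $g(x,z)=-1/(m_++m_-)$ are Herglotz functions of $z$. The flux
of $u_+$ is
\begin{equation}\label{eq:flux}
 |u_+(x)|^2\im m_+(x,z)=\e\int_x^\infty|u_+|^2 .
\end{equation}
Consequently,
\begin{equation}\label{eq:tail}
 \int_x^\infty|u_+|^2
 =\exp\Bigl(-\e\int_b^x\frac{dy}{\im m_+(y,z)}\Bigr)\int_b^\infty|u_+|^2,
\end{equation}
and similarly for $u_-$.

Let $\sM$ be the $2\times2$ spectral matrix measure of $H$ at the origin. For
compactly supported $\phi$ one has $d\mu_\phi=\hat\phi^*\,d\sM\,\hat\phi$,
where $\hat\phi(E)=\int\phi(x)(T_{11},T_{12})^{\mathsf T}(E;x,0)\,dx$ is
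entire. Uniform convergence of potentials implies vague convergence of $\sM$.

\subsection{Periodic operators}
Let $U$ be bounded and $p$-periodic, with discriminant $\Delta=\tr T(\cdot;p,0)$.
The \emph{open bands} are the components of $\{|\Delta|<2\}$. We need the
following facts from Floquet theory.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item $\Delta^2-4$ has at most $Cp$ zeros in $[-\Lambda-2,\Lambda+2]$.
\item The multiplier $\rho(z)=u_+(p)/u_+(0)$ is analytic in the upper
half-plane, with $|\rho|<1$. It is continuous up to $\R$, and
$\Delta=\rho+\rho^{-1}$.
\item The functions $m_\pm$ extend analytically across each open band. There
$u_+$ is a multiple of the Floquet solution $u$ with flux $1$ and $u(0)>0$,
$u_-$ is a multiple of $\bar u$, and $g$ is purely imaginary.
\item On an open band $\rho=e^{i\theta}$, where $\theta$ moves monotonically
between consecutive multiples of $\pi$, and
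$|\theta'|=\frac12\int_0^p|u|^2=\pi pN'$.
\item $\sM$ is absolutely continuous. Its density is
$\sM'=\frac1{2\pi}\re(\bu(0)\bu(0)^*)$ on the open bands and zero elsewhere.
\end{enumerate}

\begin{lemma}[Non-concentration of the multiplier]\label{lem:mult}
If $I\subset J$ is an interval with $|I|\ge1/p$, and $|\lambda|=1$, then
$|\{E\in I:|\rho(E)-\lambda|<s\}|\le Cs|I|$ for all $s>0$.
\end{lemma}
\begin{proof}
After subdividing, we may assume $|I|\le2/p$. Let $z$ lie at height $1/p$
above the midpoint of $I$. By \eqref{eq:flux} and \eqref{eq:sob},
$\int_x^{x+1}|u_+|^2\ge(Cp)^{-1}\int_x^\infty|u_+|^2$. Hence
$|\rho(z)|^2\le(1-1/(Cp))^{\lfloor p\rfloor}\le e^{-1/(2C)}$.
The function $(1-\bar\lambda\rho)^{-1}$ has positive real part, and its value
at $z$ is bounded. By Kolmogorov's weak-type inequality, the set
$\{|\rho-\lambda|<s\}$ has harmonic measure at most $Cs$ as seen from $z$.
On $I$ that measure has density at least $1/(C|I|)$.
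\end{proof}

\begin{lemma}[Mass of small sets]\label{lem:mass}
Suppose that $\|T(E;x,0)\|\le\Gamma$ for $0\le x\le p$ and
$E\in\sigma(H_U)\cap J$. Then $\tr\sM(Y)\le C\Gamma^2|Y|^{1/2}$ for Borel sets
$Y\subset J$.
\end{lemma}
\begin{proof}
After multiplication by a phase, $\bu(0)=a+ib$ with orthogonal real vectors
satisfying $|a|\le|b|$ and $|a||b|=1$. Since
$T(E;p,0)a=a\cos\theta-b\sin\theta$, we get
$|\bu(0)|^2\le2|b|^2\le2\Gamma/|\sin\theta|$. Next,
$\int_0^p|u'|^2=\int_0^p(E-U)|u|^2$, so (F4) gives
\[
 |\bu(0)|^2\le\frac{\Gamma^2}p\int_0^p|\bu|^2\le\frac{C\Gamma^2}p|\theta'|.
\]
Use the first bound where $|\sin\theta|>\delta$ and the second elsewhere. By
(F1) and (F5), $\tr\sM(Y)\le C\Gamma|Y|/\delta+C\Gamma^2\delta$. Take
$\delta=|Y|^{1/2}$.
\end{proof}

\section{Growth of transfer matrices on the spectrum}\label{sec:growth}
Write $H_n$, $T_n$ and $\sM_n$ for the objects associated with $V_n$, and put
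$\kappa=1/400$.

\begin{proposition}\label{prop:growth}
Under the hypotheses of Theorem~\ref{thm:main}, there are infinitely many $n$
such that $\|T_n(E;y,x)\|\le3e^{23\kappa\omega_n}$ whenever
$E\in\sigma(H_n)\cap J$ and $|y-x|\le p_n$.
\end{proposition}
\begin{proof}
By \eqref{eq:div} and monotonicity, $\omega_n\to\infty$. We consider only $n$
so large that $\kappa\omega_n\ge3$ and $4p_nd_n\le e^{-\omega_n}$. The spectra
of $H$ and $H_n$ are within Hausdorff distance $d_n\le1$. Put
$S=\sigma(H)\cap[-\Lambda-1,\Lambda+1]$. Call a pair $K,L\ge0$
\emph{admissible} if
\[
 \|T(E;y,x)\|\le e^{K+L|y-x|}\qquad(E\in S,\ x,y\in\R).
\]
By Gr\"onwall's inequality, some pair $(0,L_0)$ is admissible.

\emph{Step 1: comparison.}
Let $(K,L)$ be admissible with $K\le10\kappa\omega_n$. Let $E\in S$,
$|E-E'|\le d_n$ and $t=|y-x|\le2p_n$. The Dyson series gives
\begin{equation}\label{eq:dyson}
 \|T_n(E';y,x)-T(E;y,x)\|\le e^{K+Lt}\bigl(\exp(2d_nte^K)-1\bigr)
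 \le2e^{Lt-\omega_n/2}.
\end{equation}
It therefore suffices to find, for infinitely many $n$, an admissible pair
with
\begin{equation}\label{eq:goal}
 K\le10\kappa\omega_n,\qquad Lp_n<13\kappa\omega_n .
\end{equation}

\emph{Step 2: lowering the rate.}
Let $(K,L)$ be admissible with $K\le10\kappa\omega_n$ and
$Lp_n\ge13\kappa\omega_n$. We claim that $(K+2\kappa\omega_n,L')$ is
admissible, where $L'=L-\kappa\omega_n/p_n\ge0$.

Given $E\in S$, choose $E'\in\sigma(H_n)$ within $d_n$ of $E$, and put
$M=T_n(E';x+p_n,x)$. Since $|\tr M|\le2$ and $M^2=(\tr M)M-I$, we have
$\|M^2\|\le3\|M\|\le9e^{K+Lp_n}$ by \eqref{eq:dyson}. A second use of
\eqref{eq:dyson} yields
\[
 \|T(E;x+2p_n,x)\|\le9e^{K+Lp_n}+2e^{2Lp_n-\omega_n/2}\le e^{2L'p_n}.
\]
Indeed, each term is at most half the right side, because
$\kappa\omega_n\ge3>\log18$. Cut an arbitrary interval into pieces of length
$2p_n$ and one shorter piece, and use the old bound on the shorter piece.
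This proves the claim.

\emph{Step 3: summation.}
Suppose that no admissible pair satisfies \eqref{eq:goal} for any $n\ge n_0$.
Start with $(0,L_0)$ and go through $n=n_0,n_0+1,\dots$. Call $n$
\emph{active} if the current $K$ is at most $10\kappa\omega_n$. At an active
index apply Step 2; otherwise keep the pair. Since $L$ stays nonnegative,
$\sum_{\rm active}\omega_n/p_n\le L_0/\kappa$. If $n$ is inactive, then
$\omega_n<\frac15\sum_{j<n,\ j\text{ active}}\omega_j$. As
$\sum_{n>j}p_n^{-1}\le p_j^{-1}$,
\[
 \sum_{\rm inactive}\frac{\omega_n}{p_n}
 \le\frac15\sum_{\rm active}\frac{\omega_j}{p_j}<\infty.
\]
This contradicts \eqref{eq:div}.
\end{proof}

\section{A sum rule for period enlargement}\label{sec:sum}
Let $U$ be $p$-periodic, let $E$ lie in an open band, and write $\bu=\bu(0)$
for the Cauchy data in (F3). A real matrix $T$ of determinant one satisfies
\begin{equation}\label{eq:AB}
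 T\bu=A\bu+B\bar\bu,\qquad |A|^2-|B|^2=1,\qquad \tr T=2\re A.
\end{equation}
Put $\rb(T)=|B|$, and note that $\rb(T^{-1})=\rb(T)$. For $0<h\le1$ let
\[
 S_h=\{E\in J:|\Delta|<2\text{ on }[E-2h,E+2h]\}.
\]

\begin{lemma}[Local sum rule; cf.\ \cite{DK,Kil}]\label{lem:sum}
Let $P\in p\N$, let $W$ be supported in $[0,P]$, and suppose
$|U|,|U+W|\le R$. If $\widetilde T(E)$ is the transfer matrix of $U+W$ across
$[0,P]$, then
\[
 \int_{S_h}\log\bigl(1+\rb(\widetilde T(E))^2\bigr)\,dE\le\frac Ch\|W\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
For $0\le\tau\le1$, let $G_\tau(z)$ be the resolvent for $U+\tau W$ and
$g_\tau$ its diagonal. Let $f$ be the solution for $U+\tau W$ that equals
$u_+$ on $[P,\infty)$. On $(-\infty,0]$ write $f=a_\tau u_++b_\tau u_-$.
Variation of constants gives the standard identity
$\partial_\tau\log a_\tau=\int Wg_\tau\,dx$. By the resolvent identity,
\[
 a_1=\exp\Bigl(\int Wg_0\,dx+F\Bigr),\qquad
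 F(z)=-\int_0^1\tau\tr(WG_\tau WG_0)\,d\tau .
\]
On the open bands $g_0$ is purely imaginary and
$|a_1|^2=1+\rb(\widetilde T)^2$. Thus $\re F$ extends continuously to them,
with value $\frac12\log(1+\rb(\widetilde T)^2)\ge0$.

For $z=E+iy$ we have
$\|WG_\tau\|_{\rm HS}^2=y^{-1}\int W^2\im g_\tau\,dx$. Since
$\im g_\tau(x,i)\le C$, the Herglotz representation gives
$\int_{|E|\le\Lambda+1}\im g_\tau(x,E+iy)\,dE\le C$ for $0<y\le1$. Hence
\[
 \int_{|E|\le\Lambda+1}|F(E+iy)|\,dE\le Cy^{-1}\|W\|_{L^2}^2 .
\]
Choose a smooth $\chi\ge0$ that equals $1$ on $S_h$, is supported within
distance $h$ of $S_h$, and satisfies $|\chi^{(k)}|\le Ch^{-k}$ for $k\le2$.
Put $\Phi(y)=\re\int\chi(E)F(E+iy)\,dE$. Since $\partial_yF=i\partial_EF$,
integration by parts gives $|\Phi^{(k)}(y)|\le Ch^{-k}y^{-1}\|W\|_{L^2}^2$.
The lemma now follows from
\[
 \Phi(0+)=\Phi(h)-h\Phi'(h)+\int_0^hy\,\Phi''(y)\,dy.\qedhere
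\]
\end{proof}

\begin{proposition}[Stability of the spectral density]\label{prop:step}
Let $U$ be $p$-periodic and $\widetilde U$ be $P$-periodic, with $P\in p\N$.
Suppose that $p\int_0^P|\widetilde U-U|^2\le s^6$, where $0<s\le1/2$. Then
$\widetilde\sM'(E)\ge(1-s)\sM'(E)$ for all $E\in J$ outside a set of measure
at most $Cs$.
\end{proposition}
\begin{proof}
Only $E\in\sigma(H_U)$ matter. Take $h=s/p$, and let $A,B$ be the
coefficients \eqref{eq:AB} of the monodromy matrix of $\widetilde U$. Outside
a set of measure $Cs$ we have
\[
 E\in S_h,\qquad |B|\le s^2/4,\qquad |\widetilde\rho\pm1|\ge s.
\]
The first property follows from (F1). The second follows from Chebyshev's
inequality, since the bound in Lemma~\ref{lem:sum} is at most $Cs^5$. The
third follows from Lemma~\ref{lem:mult}.

For these energies,
$\widetilde\Delta^2-4=(\widetilde\rho-\widetilde\rho^{-1})^2$ has modulus at
least $s^2$. It also equals $4|B|^2-4(\im A)^2$, and $4|B|^2<s^2$. Hence it is
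negative, and $|\im A|\ge s/2$. So $E$ lies in an open band of $\widetilde U$.
Up to a phase, the Floquet data of flux one are
$\widetilde\bu=(\bu+w\bar\bu)/\sqrt{1-|w|^2}$ with $|w|<1$. The eigenvector
equation reads $2iw\im A=B-w^2\bar B$, which gives $|w|\le s/2$. For
$\xi\in\R^2$ we obtain
\[
 |\xi\cdot\widetilde\bu|^2\ge\frac{1-|w|}{1+|w|}\,|\xi\cdot\bu|^2
 \ge(1-s)|\xi\cdot\bu|^2 .
\]
Now apply (F5).
\end{proof}

\section{The velocity on the absolutely continuous subspace}\label{sec:vel}
In this section $V$ is any Bohr almost periodic potential. Translation on its
hull is minimal and uniquely ergodic. Write $\EE$ for the Haar average over
elements $W$ of the hull, and $g_W(z)$ for their diagonal Green functions at
$0$. With the Poisson kernel $\Pi_z(t)=\pi^{-1}\im(t-z)^{-1}$, one has
$\EE\im g_W(z)=\pi\int\Pi_z\,dN$.

Remling's theorem \cite{Rem}, which extends results of Kotani \cite{Kot},
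states that every right limit of a bounded half-line potential satisfies
$m_+(E+i0)=-\overline{m_-(E+i0)}$ for a.e.\ $E$ in the essential support of
the half-line absolutely continuous spectrum. Every $W$ in the hull is both a
right and a left limit of $V$. Hence, for every such $W$,
\begin{equation}\label{eq:refl}
 \re g_W=0,\qquad 2\im m_\pm\,\im g_W=1\qquad\text{a.e.\ on }\Sigma .
\end{equation}
We remove a null set from $\Sigma$ so that the singular parts of $dN$ and
$\sM$ give it no weight. Then $\Pac=\one_\Sigma(H)$.

\subsection{Decay of the Weyl solutions}
\begin{lemma}\label{lem:local}
One has $0<N'<\infty$ a.e.\ on $\Sigma$. If $K\subset\Sigma$ is compact and
$a,b>0$, then
\[
 \e\int_b^{a/\e}\frac{dx}{\im m_\pm(\pm x,E+i\e)}\longrightarrow\frac{2a}{v(E)}
 \qquad\text{in measure on $K$, as }\e\downarrow0.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: Kotani's formula} \cite{Kot}.
Let $\varpi(z)=\int_\Sigma\Pi_z$. Then $\varpi(E+i\e)\to1$ a.e.\ on $\Sigma$.
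A positive harmonic function dominates the Poisson integral of its boundary
values. So \eqref{eq:refl} and Cauchy--Schwarz give, for every $W$,
\[
 \varpi(z)^2\le2\im m_\pm(z)\int_\Sigma\Pi_z\im g_W\le2\im m_\pm(z)\im g_W(z).
\]
Also $(\im m_++\im m_-)\im g_W\le1$. Together these imply
\begin{equation}\label{eq:pinch}
 \varpi^2\le2\im m_\pm\im g_W\le2-\varpi^2,\qquad
 \varpi(z)^2\im g_W(z)\le\int_\Sigma\Pi_z\im g_W .
\end{equation}
Fatou's lemma gives $\EE\im g_W(E+i0)\le\pi N'(E)$ a.e. Averaging the last
inequality in \eqref{eq:pinch} and letting $z\to E$ gives the reverse
inequality a.e.\ on $\Sigma$. Thus
\begin{equation}\label{eq:kot}
 \pi N'(E)=\EE\im g_W(E+i0)\in(0,\infty)\qquad\text{a.e.\ on }\Sigma.
\end{equation}
By the first part of \eqref{eq:pinch}, it remains to prove that
\begin{equation}\label{eq:law}
 I_\e(E):=\avg_{b\le x\le a/\e}\im g(\pm x,E+i\e)\longrightarrow\pi N'(E)
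 \quad\text{in }L^1(K).
\end{equation}

\emph{Step 2: uniformity on the hull.}
The exponential Herglotz representation gives
\[
 \log g_W(z)-\log g_W(z')=\int\Bigl(\frac1{t-z}-\frac1{t-z'}\Bigr)\xi_W(t)\,dt,
\]
where $\xi_W=\pi^{-1}\arg g_W(\cdot+i0)-\frac12$ is bounded by $\frac12$ and
vanishes a.e.\ on $K$. Take $z=E+i\e$ and $z'=E+i\e'$ with $E\in K$, and let
$K_\delta$ be the $\delta$-neighborhood of $K$. By the $L^2$ bound for the
Cauchy transform, the part $t\in K_\delta$ has $L^2(dE)$ norm at most
$C|K_\delta\setminus K|^{1/2}$. The rest is at most $C|\e-\e'|/\delta$.
Since $|K_\delta\setminus K|\to0$, the functions $\log g_W(\cdot+i\e)$
converge in $L^2(K)$ as $\e\downarrow0$, uniformly in $W$.

\emph{Step 3: averaging.}
For $k\in\N$ put $h_{k,W}=\min(|g_W|,k)\sin\arg g_W\le\im g_W$. This is a
Lipschitz function of $\log g_W$. By Step 2, the continuous maps
$W\mapsto h_{k,W}(\cdot+i\e)\in L^1(K)$ converge uniformly as $\e\downarrow0$.
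By unique ergodicity, their averages over the translates in \eqref{eq:law}
tend to $\EE h_{k,W}(\cdot+i0)$ in $L^1(K)$. As $k\to\infty$, this limit
increases to $\pi N'$ by \eqref{eq:kot}. Therefore
$(\pi N'-I_\e)_+\to0$ in $L^1(K)$.

Unique ergodicity also shows that the Herglotz functions
$z\mapsto\avg_xg(\pm x,z+i\e)$ converge to $\EE g_W(z)$. So
$I_\e\,dE\to\pi\,dN$ vaguely. Since $K$ is compact and contained in $\Sigma$,
$\limsup\int_KI_\e\le\pi\int_KN'$. The two bounds prove \eqref{eq:law}.
\end{proof}

\subsection{The limiting distribution of the speed}
For a Borel set $Y\subset\R$, Plancherel's theorem gives
\begin{equation}\label{eq:abel}
 \begin{aligned}
 \mathcal P_\e(Y;\psi)&:=2\e\int_0^\infty e^{-2\e t}\|\one_Ye^{-itH}\psi\|^2dt\\
 &\phantom:=\frac\e\pi\int_\R\|\one_Y(H-E-i\e)^{-1}\psi\|^2dE .
 \end{aligned}
\end{equation}

\begin{lemma}\label{lem:abel}
For $\psi\in\Hac$ and $a>0$,
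$\mathcal P_\e(\{|x|>a/\e\};\psi)\to\int e^{-2a/v}\,d\mu_\psi$ as
$\e\downarrow0$.
\end{lemma}
\begin{proof}
By density we may take $\psi=\one_K(H)\phi$, where $K\subset\Sigma$ is compact
and $\phi$ is supported in $[-b,b]$. Put $w_E=(H-E-i\e)^{-1}\phi$. By the
spectral theorem,
\[
 \frac\e\pi\int\|(\one_K(H)-\one_K(E))w_E\|^2dE
 =\iint\Pi_{t+i\e}(E)\,|\one_K(t)-\one_K(E)|\,dE\,d\mu_\phi(t).
\]
The inner integral tends to zero for $t\notin K$ and at density points of $K$,
hence $\mu_\phi$-a.e. So, uniformly in $Y$,
\[
 \mathcal P_\e(Y;\psi)=\frac\e\pi\int_K\|\one_Yw_E\|^2dE+o(1).
\]
The functions $\frac\e\pi\|w_E\|^2$ tend to $\mu_\phi'(E)$ a.e., and their
integrals over $K$ tend to $\|\psi\|^2=\int_K\mu_\phi'$. They therefore
converge in $L^1(K)$. The part with $|x|\le b$ tends to zero in $L^1(K)$, by
the RAGE theorem for $\psi$.

For $\pm x>b$ the function $w_E$ is a multiple of $u_\pm$. By \eqref{eq:tail}
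and Lemma~\ref{lem:local},
$\|\one_{\pm x>a/\e}w_E\|^2=\tau_\pm\|\one_{\pm x>b}w_E\|^2$, where
$0\le\tau_\pm\le1$ and $\tau_\pm\to e^{-2a/v}$ in measure on $K$. Add the two
signs and integrate over $K$.
\end{proof}

\begin{proposition}\label{prop:dist}
If $\psi\in\Hac$ and $f$ is bounded and continuous on $[0,\infty)$, then
$f(|X_H(t)|/t)\psi\to f(v(H))\psi$ as $t\to\infty$.
\end{proposition}
\begin{proof}
First let $\psi\in H^2\cap\Hac$, $f(0)=0$ and $f'\in C_c^\infty(0,\infty)$.
Put
\[
 F_t(s)=\langle\psi,f(|X_H(st)|/t)\psi\rangle,\qquad
 F(s)=\int f(sv)\,d\mu_\psi .
\]
For $\lambda>0$, Lemma~\ref{lem:abel} with $\e=\lambda/(2t)$ gives
\begin{align*}
 \lambda\int_0^\infty e^{-\lambda s}F_t(s)\,ds
 &=\int_0^\infty f'(r)\,\mathcal P_\e(\{|x|>rt\};\psi)\,dr\\
 &\longrightarrow\iint f'(r)e^{-\lambda r/v}\,dr\,d\mu_\psi
 =\lambda\int_0^\infty e^{-\lambda s}F(s)\,ds .
\end{align*}
The $F_t$ are uniformly bounded. The continuity equation gives
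$|F_t'|\le C\|f'\|_\infty\|\psi\|_{H^1}^2$. By the Arzel\`a--Ascoli theorem and
uniqueness of Laplace transforms, $F_t(1)\to F(1)$.

Hence the distribution of $|X_H(t)|/t$ in the state $\psi$ converges weakly to
that of $v(H)$. By density and polarization,
$\langle\phi,f(|X_H(t)|/t)\psi\rangle\to\langle\phi,f(v(H))\psi\rangle$ for
all $\phi,\psi\in\Hac$ and all bounded continuous $f$. Expand
$\|f(|X_H(t)|/t)\psi-f(v(H))\psi\|^2$ and apply this to $f$ and to $|f|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
Let $c_k(x)=k\tanh(x/k)$, so that $|c_k(x)|\le|x|$ and
$|x-c_k(x)|\le x^2/k$. By \eqref{eq:heis},
\begin{equation}\label{eq:ck}
 \limsup_{t\to\infty}\|c_k(X_H(t)/t)\psi\|\le C\|\psi\|_{H^1}
\end{equation}
for $\psi\in\mathcal D$. Since $c_k$ is bounded, this extends to
$\psi\in H^1$. Next,
\begin{equation}\label{eq:trunc}
 \lim_{k\to\infty}\limsup_{t\to\infty}
 \|Q_H(t)\psi-c_k(X_H(t)/t)\psi\|=0 .
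\end{equation}
For $\psi\in C_c^\infty$ this follows from \eqref{eq:heis} and
\eqref{eq:four}. It extends to $H^1$ by \eqref{eq:heis} and \eqref{eq:ck}.

Davies and Simon \cite{DS} proved that, for a bounded potential on the line,
the operators $e^{itH}\one_{\pm x>0}e^{-itH}$ converge strongly on $\Hac$ to
complementary orthogonal projections of $\Hac$. So $\sgn X_H(t)$ converges
strongly there to a unitary operator $\mathcal S$ on $\Hac$. Let
$\psi\in H^1\cap\Hac$. Since $c_k$ is odd, Proposition~\ref{prop:dist} gives
$c_k(X_H(t)/t)\psi\to\mathcal Sc_k(v(H))\psi$. By \eqref{eq:ck} and monotone
convergence, $\psi\in\Dom(v(H))$. Then \eqref{eq:trunc} shows that
$Q_H(t)\psi\to\mathcal Sv(H)\psi$.

Finally, let $\psi\in\mathcal D$ and $\phi\in H^1\cap\Hac$. Since $Q_H(t)$ is
symmetric and $Q\phi\in\Hac$,
\[
 \langle\phi,Q_H(t)\psi\rangle\longrightarrow
 \langle Q\phi,\Pac\psi\rangle=\langle\phi,Q\Pac\psi\rangle .
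\]
Such $\phi$ are dense in $\Hac$, so \eqref{eq:lower} follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:power}}\label{sec:main}
Put $s_n=(p_np_{n+1}\|V_{n+1}-V_n\|_\infty^2)^{1/6}$ and
$r_n=\sum_{j\ge n}s_j$. Since $\omega_n$ is nondecreasing and $p_n$ grows at
least geometrically, \eqref{eq:H} gives
\begin{equation}\label{eq:rn}
 r_n=O\bigl(p_n^{(1-2\beta)/6}e^{-\omega_n/3}\bigr).
\end{equation}
Let $R$ bound all the $V_n$, and suppose that $p_n\ge1$ and $r_n\le1/2$. Apply
Proposition~\ref{prop:step} to each pair $V_j,V_{j+1}$ with $j\ge n$, and let
$Y_n$ be the union of the exceptional sets. Then
$\sM_j\ge(1-r_n)\one_{J\setminus Y_n}\sM_n$ for all $j\ge n$. This inequality
passes to the vague limit, and its right side is absolutely continuous. Hence
\begin{equation}\label{eq:key}
 \sM_{\rm ac}\ge(1-r_n)\one_{J\setminus Y_n}\sM_n,\qquad
 |Y_n|\le C(R,\Lambda)\,r_n .
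\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\to\infty$ along the indices given by Proposition~\ref{prop:growth}. By
Lemma~\ref{lem:mass} and \eqref{eq:rn},
\[
 \tr\sM_n(Y_n)=O\bigl(e^{(46\kappa-1/6)\omega_n}\bigr)\longrightarrow0 .
\]
For continuous $f\ge0$ supported in $J$, \eqref{eq:key} now gives
\[
 \int f\,d\tr\sM_{\rm ac}\ge\lim_n\int f\,d\tr\sM_n=\int f\,d\tr\sM .
\]
As $\Lambda$ is arbitrary, the spectrum is purely absolutely continuous. The
potential is a uniform limit of continuous periodic functions, so
Theorem~\ref{thm:ap} applies. Together with \eqref{eq:heis} and $v>0$, it shows
that $H$ is strongly ballistic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Add the approximant $V_0=0$ with $p_0=p_1$. Replace each potential $U$ by
$\lambda^{-2}U(\cdot/\lambda)$. Up to unitary equivalence, this divides the
operators by $\lambda^2$. It multiplies the periods by $\lambda$ and each $s_n$
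by $\lambda^{-1/3}$. For large $\lambda$ we may use \eqref{eq:key} with $n=0$
and $R=\Lambda=1$. The free density is positive definite on $(0,1]$. Undoing
the scaling, we find that $\sM_{\rm ac}$ has a positive definite density on
$[0,\lambda^2]$ outside a set of measure $O(\lambda^{5/3})$. This proves the
first assertion.

If $\psi\ne0$ has compact support, then $\hat\psi$ is entire and not
identically zero. Thus $\Pac\psi\ne0$, and \eqref{eq:lower} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
For sufficiency in (a), take $\beta=1$ and $\omega_n=\eta p_n/2$. For
sufficiency in (b), take $\beta=1$ and $\omega_n=\Omega(p_{n+1})/4$, and note
that $4\omega_n/p_n\ge\int_{p_n}^{p_{n+1}}\Omega(t)t^{-2}dt$.

Necessity follows from Theorem~\ref{thm:sharp}, proved below. Use part (i) if
$\alpha<1/2$, and part (iii) with $\omega_n=n^2$ if $\eta=0$. If the integral
in (b) converges, use part (iii) with $\omega_n=\Omega(2^{n+1})$.
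\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mom}]
The distributions of $|X_H(t)|/t$ converge weakly by
Proposition~\ref{prop:dist}. Their fourth moments are bounded by
\eqref{eq:four}, so all lower moments converge. The lower bound for $r=4$
follows from the case $r=2$ by Cauchy--Schwarz.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:ex}
\subsection{Products of two nearby matrices}
Identify $\R^2$ with $\mathbb C$. A real-linear map
$\zeta\mapsto A\zeta+B\bar\zeta$ has norm $|A|+|B|$, trace $2\re A$ and
determinant $|A|^2-|B|^2$. For sequences of nonnegative random variables,
write $\mathcal X\lesssim\mathcal Y$ if $\mathcal X/\mathcal Y$ is bounded in
probability, and $\mathcal X\asymp\mathcal Y$ if also
$\mathcal Y\lesssim\mathcal X$. The symbol $o(\cdot)$ also refers to
convergence in probability.

\begin{lemma}[cf.\ \cite{PF}]\label{lem:word}
Let $T$ be a product of $\nu$ maps $\zeta\mapsto A\zeta\pm B\bar\zeta$ with
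independent fair signs, where $|A|^2-|B|^2=1$. Consider any sequence of
parameters along which $\nu\to\infty$, $0<|B|\to0$, and $|\sin(2\arg A)|$ stays
bounded away from zero. Then $\log\|T\|\gtrsim|B|\sqrt\nu$.
\end{lemma}
\begin{proof}
Put $\delta=|B/A|$ and $\theta=\arg A$. The orbit of $\zeta_0=1$ satisfies
$\zeta_{j+1}=A\zeta_j(1+\xi_j\delta e_j)$. Here $\xi_j$ is the next sign, and
$e_j=B\bar\zeta_j/(\delta A\zeta_j)$ has modulus one and depends only on the
earlier signs. Since $e_{j+1}=e^{-2i\theta}e_j+O(\delta)$, we have
$(1-e^{-4i\theta})\sum e_j^2=O(1+\nu\delta)$. So $\sum e_j^2=o(\nu)$, uniformly
in the signs. Using $\log|A|=\delta^2/2+O(\delta^4)$ and expanding the
logarithms, we find
\[
 \frac{\log|\zeta_\nu|}{\delta\sqrt\nu}
 =\bigl(\tfrac12+o(1)\bigr)\delta\sqrt\nu
 +\frac1{\sqrt\nu}\sum_{j<\nu}\xi_j\re e_j .
\]
Since $\sum(\re e_j)^2=\nu/2+o(\nu)$, the martingale central limit theorem shows
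that the last term tends in law to a centered Gaussian of variance $1/2$. Along
any subsequence on which $\delta\sqrt\nu$ converges in $[0,\infty]$, the left
side therefore has a limit law with no atom at zero. Finally,
$\log\|T\|\ge|\log|\zeta_\nu||$ because $\det T=1$.
\end{proof}

\subsection{Reducing the periodic velocity}
Write $Q_U$ for the asymptotic velocity of a periodic operator $H_U$.

\begin{proposition}\label{prop:slow}
Let $U$ be continuous and $p$-periodic, with $\|U\|_\infty<R$. Fix $q\ge1$,
$\delta>0$ and $\phi_1,\dots,\phi_k\in C_c^\infty$. Let $\gamma\to0$ along a
sequence, and let $P_0=p,P_1,\dots,P_q$ depend on $\gamma$ in such a way that
the ratios $P_{i+1}/P_i$ lie in $4\N$ and tend to infinity, and
\[
 \gamma^2P_{q-1}\to0,\qquad \gamma^2P_q\to\infty,\qquad
 P_i^{-1}\log P_i\le\gamma\quad(1\le i<q).
\]
For small $\gamma$ there are continuous $P_i$-periodic potentials $U_i$, with
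$U_0=U$, such that $\|Q_{U_q}\phi_j\|<\delta$ for all $j$ and
\[
 \|U_1-U_0\|_\infty\le\gamma,\qquad
 \|U_{i+1}-U_i\|_\infty\le P_i^{-1}\log P_i\quad(1\le i<q).
\]
\end{proposition}
\begin{proof}
Fix $\Lambda>R$ and a finite union $F\subset J$ of compact intervals in the
open bands of $U$. Both will be specified in Step 4. For $E$ near $F$, let $u$
be the Floquet solution (F3) of $U$, and identify $\zeta\in\mathbb C$ with
$\re(\zeta\bu(0))\in\R^2$. In this frame the matrix \eqref{eq:AB} acts as
$\zeta\mapsto A\zeta+\bar B\bar\zeta$, and
$\log\|T\|=\operatorname{arsinh}\rb(T)$. The frame depends smoothly on $E$.

\emph{Step 1: a random construction.}
Choose $w\in C_c(0,p)$ with $0\le w\le1$ such that $\int wu^2\ne0$ for a.e.\
$E\in F$. A narrow bump will do: $u$ has no zeros, and by analyticity it is
enough to test one energy in each band meeting $F$. Put $w_0=\gamma w$.

For $1\le i<q$, let $\ell_i$ be the least multiple of $p$ that is at least
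$P_i/\log P_i$. Let $\chi_i$ be a continuous function with values in $[0,1]$,
supported in $[0,\ell_i]$ and equal to $1$ on $[1,\ell_i-1]$. Put
$w_i=\tau_i\chi_i$, where $\tau_i$ is uniform on $[0,1/\ell_i]$.

Given $U_i$, divide $[0,P_{i+1}]$ into pairs of consecutive cells of length
$P_i$. In each pair choose one cell by a fair coin, and add the translate of
$w_i$ to that cell. The periodic extension is $U_{i+1}$. We also take $E$
uniform on $F$. All these choices are independent.

All potentials that occur are $U+O(\gamma)$. By Lemma~\ref{lem:sum}, the
transfer matrix across a block with endpoints in $p\Z$ and length
$L\le2P_{q-1}$ satisfies
\begin{equation}\label{eq:block}
 \rb(T)\lesssim\gamma\sqrt L .
\end{equation}
It is therefore within $\lesssim\gamma\sqrt L$ of a rotation.

Put $\e_i=\gamma\sqrt{P_i}$, and let $M_i$ be the monodromy matrix of $U_i$.
Steps 2 and 3 are carried out for $i=0,\dots,q-1$ in turn. For $i\ge1$ they use
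the induction hypothesis $\rb(M_i)\asymp\e_i$.

\emph{Step 2: the two orders of a pair differ.}
Let $M_i'$ be the transfer matrix of $U_i+w_i$ across $[0,P_i]$. A pair
contributes $G_+=M_iM_i'$ or $G_-=M_i'M_i$. We claim that
\begin{equation}\label{eq:comm}
 \|G_+-G_-\|\asymp\e_i .
\end{equation}
The commutator of $T$ with the rotation $e^{i\varphi}$ has norm
$2\rb(T)|\sin\varphi|$. The matrix $M_0$ is a rotation other than $\pm I$, and
variation of constants gives $\rb(M_0')=\frac\gamma2|\int wu^2|+O(\gamma^2)$.
This proves \eqref{eq:comm} for $i=0$.

For $i\ge1$, let $Z(E)$ and $Z'(E)$ be the transfer matrices of $U_i$ and
$U_i+w_i$ across $[0,\ell_i]$. Then $M_i'=M_iZ^{-1}Z'$ and
\[
 Z'(E)=(I+O(\gamma))\,Z(E-\tau_i)\,(I+O(\gamma)).
\]
The energy $E-\tau_i$ has a bounded density and is independent of $U_i$, so
\eqref{eq:block} applies to it as well. The two frames differ by $O(\gamma)$.
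Since $\ell_i=o(P_i)$, there are angles with $Z=e^{i\varphi}+o(\e_i)$ and
$Z'=e^{i\varphi'}+o(\e_i)$, where $\varphi$ does not depend on $\tau_i$.

Condition on $E$ and $U_i$. Apply Lemma~\ref{lem:mult} on $[E-1/\ell_i,E]$ to
the $\ell_i$-periodic extension of $U_i|_{[0,\ell_i]}$. Its multiplier at
$E-\tau_i$ lies within $s$ of one of the four points $\pm e^{\pm i\varphi}$ with
probability at most $Cs$. That multiplier is an eigenvalue of $Z(E-\tau_i)$, so
it equals $e^{\pm i\varphi'}+o(1)$. Hence $|\sin(\varphi'-\varphi)|\asymp1$. Now
$G_+-G_-=M_i[M_i,Z^{-1}Z']$ has norm
$2\rb(M_i)|\sin(\varphi'-\varphi)|+o(\e_i)$, which proves \eqref{eq:comm}.

\emph{Step 3: amplification.}
By \eqref{eq:block} and \eqref{eq:comm}, both $G_\pm$ are within
$\lesssim\e_i$ of one rotation $e^{i\theta}$. The matrix $G_+$ is the monodromy
of a $2P_i$-periodic potential that is independent of $E$.
Lemma~\ref{lem:mult} with $\lambda^4=1$ therefore gives $|\sin2\theta|\asymp1$.

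The eigenvalues of $\frac12(G_++G_-)$ are thus nonreal and separated. So a real
matrix within $\lesssim\e_i$ of $I$ conjugates this mean to multiplication by a
number $A=e^{i\theta}+o(1)$. After this conjugation,
$G_\pm\zeta=(A\pm A')\zeta\pm B\bar\zeta$. The two maps have the same trace and
determinant, so $\re A'=\re(\bar AA')=0$. As $A\notin\R$, this forces $A'=0$. By
\eqref{eq:comm}, $|B|\asymp\e_i$.

Lemma~\ref{lem:word} holds along arbitrary parameter sequences, so we may apply
it conditionally on everything except the coins of this stage. The conjugation
changes $\log\|T\|$ by $\lesssim\e_i$. Hence the transfer matrix across any
$\nu\to\infty$ consecutive pairs within one period satisfies
\begin{equation}\label{eq:amp}
 \log\|T\|\gtrsim\e_i\sqrt\nu .
\end{equation}
If $i+1<q$, take $\nu=P_{i+1}/(2P_i)$. Together with \eqref{eq:block}, this gives
$\rb(M_{i+1})\asymp\e_{i+1}$ and continues the induction.

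\emph{Step 4: the velocity.}
Put $P=P_q$, and let $x$ range over $p\Z\cap[0,P)$. The interval $[x,x+P/2]$
consists of at least $P/(4P_{q-1})-1$ pairs of the last stage and two shorter
blocks. By \eqref{eq:block}, \eqref{eq:amp} and $\e_q\to\infty$, we have
$\|T(E;x+P/2,x)\|\to\infty$ in probability, uniformly in $x$. Return to
Euclidean norms, and put $\overline T(E)=\avg_x\|T(E;x+P/2,x)\|\ge1$. We can
choose realizations of the potentials for which
$\int_F\overline T^{-1}dE\to0$.

Let $\tilde u$ be the Floquet solution of $U_q$ with flux one, and let $v$ be
its speed. By \eqref{eq:Tu}, \eqref{eq:sob} and (F4),
\[
 \overline T\le\avg_x|\tilde\bu(x)|^2\le C_1/v
\]
on the open bands of $U_q$ in $J$. Here $C_1$ depends only on $p,R,\Lambda$.
Therefore
\[
 \avg_x\int_{\sigma(H_{U_q})\cap J}v^2|\tilde\bu(x)|^2dE
 \le C_1^2\int_{\sigma(H_{U_q})\cap J}\frac{dE}{\overline T}
 \le C_1^2\,|(\sigma(H_U)\cap J)\setminus F|+o(1).
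\]
The last step uses that $\sigma(H_{U_q})$ lies within $O(\gamma)$ of
$\sigma(H_U)$. Translate all the $U_i$ by an $x$ for which the integral is at
most its average. This leaves $U$ unchanged. By (F5), the right side then bounds
$\int_Jv^2\,d\tr\sM$ for $U_q$.

By Theorem~\ref{thm:ap}, $\|Q_{U_q}\phi_j\|^2=\int v^2d\mu_{\phi_j}$. By
\eqref{eq:heis}, the energies outside $J$ contribute at most
\[
 C(R)\|\one_{\R\setminus J}(H_{U_q})\phi_j\|_{H^1}^2
 \le C(R)\Lambda^{-1}\|\phi_j\|_{H^2}^2 .
\]
On $J$, $|\hat\phi_j|$ is bounded in terms of $\phi_j,R,\Lambda$. Choose first
$\Lambda$ large, then $F$ filling most of $\sigma(H_U)\cap J$, and then $\gamma$
small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(i)} and \textup{(ii)}]
Let $\{\phi_j\}\subset C_c^\infty$ be dense in $H^1$. Start with $V_1=0$ and
$p_1=1$. In round $k$, apply Proposition~\ref{prop:slow} to the last approximant
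$U$, of period $p$, with $\phi_1,\dots,\phi_k$ and $\delta=1/k$. Append
$U_1,\dots,U_q$ to the list of approximants.

For (i), take $q=1$, $P_1\to\infty$ and
$\gamma^2=\min\{f(P_1),\log P_1\}/P_1$. Then $\gamma=o(f(P_1)P_1^{-1/2})$.

For (ii) we may assume $\alpha>1/2$. Choose $1<a<1/\alpha$ and $q$ with
$a^{q-1}<2<a^q$, and take $P_i$ comparable to $\gamma^{-a^i}$ for $i\ge1$. Then
$\|U_q-U_i\|_\infty=o(P_{i+1}^{-\alpha})$ for $0\le i<q$. Give the approximants
$U_0,\dots,U_{q-1}$ the weight $\omega_n=p$. These weights are nondecreasing, and
$\omega_n/p_n=1$ once in every round.

In both cases, for small $\gamma$, the required bounds on $d_n$ in this round
hold strictly with $U_q$ in place of $V$. Choose $t_k\ge k$ with
$\|Q_{H_{U_q}}(t_k)\phi_j\|<1/k$ for $j\le k$. These finitely many strict
inequalities, together with $\|U_q\|_\infty<R$, persist on a closed ball about
$U_q$ in $L^\infty$. Make all later rounds so small that they converge and stay
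in this ball.

The limit $V$ obeys the required bounds, and $Q_H(t_k)\phi_j\to0$ for each $j$.
By \eqref{eq:heis}, $t_k^{-1}X_H(t_k)\psi\to0$ for all $\psi\in\mathcal D$. Then
\eqref{eq:lower} gives $\Pac=0$.
\end{proof}

\subsection{An exponentially decaying ground state}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(iii)}]
It is enough to achieve $\|V\|_\infty\le3$. Indeed, one can apply that case to the
weights $\omega_{n+i}$ and pass to $4^{-i}V(2^{-i}x)$. Replacing $\omega_n$ by
$n+\sum_{j\le n}\omega_j$ preserves convergence of the series, so we may assume
$\omega_{n+1}\ge\omega_n+1$. Take $n_0$ large, in particular so that
$\sum_{n\ge n_0}\omega_n/p_n\le0.1$. For $n<n_0$ put $V_n=0$.

Fix a smooth function $h$ that vanishes near $(-\infty,0]$, equals $1$ on
$[1,\infty)$, and satisfies $0\le h'\le2$. Put $h_n(x)=h(x)h(p_n-x)$. For
$n\ge n_0$ we construct smooth even $p_n$-periodic functions $0<u_n\le1$, with
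$u_n(0)=1$, such that
\begin{equation}\label{eq:ind}
 u_n\ge\tfrac14\text{ on }[-1,1],\qquad
 \varrho_n:=\int_0^{p_n}h_nu_n^{-2}\ge e^{0.85p_n}.
\end{equation}
The approximants are $V_n=u_n''/u_n$.

With $p=p_{n_0}$, let
\[
 u_{n_0}(x)=\exp\Bigl(-\int_0^xh(y)\tanh(p/2-y)\,dy\Bigr),\qquad 0\le x\le p/2.
\]
This function is constant near $0$ and is a multiple of $\cosh(p/2-x)$ on
$[1,p/2]$. So its even periodic extension is smooth. Direct computation gives
$-2\le V_{n_0}\le1$ and $u_{n_0}\ge e^{-1}$ on $[-1,1]$. Moreover,
$\varrho_{n_0}\ge\cosh^2(p/2-1)/\cosh^21\ge e^{0.9p}$.

Given $u_n$, put $\lambda_n=e^{\omega_n}/\varrho_n\le e^{-0.75p_n}$ and
\[
 f_n(x)=1-\frac{1-\lambda_n}{\varrho_n}\int_0^xh_nu_n^{-2},\qquad 0\le x\le p_n .
\]
This function decreases from $1$ to $\lambda_n$ and is constant near both ends.
Extend it to be even and $2p_n$-periodic, and set $u_{n+1}=u_nf_n$. Then
\[
 \varrho_{n+1}\ge\int_0^{p_n}\frac{h_n}{u_n^2f_n^2}
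 =\frac{\varrho_n}{1-\lambda_n}\int_0^{p_n}\frac{-f_n'}{f_n^2}
 =\frac{\varrho_n}{\lambda_n}=\varrho_n^2e^{-\omega_n}.
\]
Thus $p_n^{-1}\log\varrho_n$ decreases by at most $\omega_n/(2p_n)$ in this step,
and by at most $0.05$ in total. On $[-1,1]$ we have $f_n\ge1-16e^{-0.85p_n}$, and
the product of these factors exceeds $e/4$ when $n_0$ is large. So \eqref{eq:ind}
persists.

On $[0,p_n]$,
\[
 V_{n+1}-V_n=\frac{(u_n^2f_n')'}{u_n^2f_n}
 =-\frac{(1-\lambda_n)h_n'}{\varrho_nu_n^2f_n}.
\]
The support of $h_n'$ lies within distance $1$ of $p_n\Z$, where $u_n\ge1/4$.
Hence $\|V_{n+1}-V_n\|_\infty\le32/(\varrho_n\lambda_n)=32e^{-\omega_n}$. The limit
$V$ satisfies $d_n\le64e^{-\omega_n}$ for $n\ge n_0$, and $-3\le V_n\le1.21$ if
$n_0$ is large. The functions $u_n$ decrease to the solution of $u''=Vu$ with
$u(0)=1$ and $u'(0)=0$.

Let $p_n/2\le x\le p_n$ and $y=p_n-x$. By the symmetry of $u_n$,
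\[
 0\le u(x)\le u_n(x)f_n(x)\le\lambda_n+\frac{\vartheta(y)}{\varrho_n},\qquad
 \vartheta(y)=u_n(y)\int_0^yu_n^{-2}.
\]
The function $\vartheta\ge0$ solves $\vartheta''=V_n\vartheta$ with
$\vartheta(0)=0$ and $\vartheta'(0)=1$. Hence
$\vartheta(y)\le e^{1.1y}\le e^{0.55p_n}$, and
$u(x)\le2e^{-0.3p_n}\le2e^{-0.3x}$. Since $u$ is even, it is an exponentially
decaying eigenfunction. The equation gives the same decay for $u'$ and $u''$. In
particular, $u\in\mathcal D$ and $\|X_H(t)u\|$ is constant.
\end{proof}

\section{Remarks and open questions}
\begin{remark}[Endpoints]
Theorem~\ref{thm:main} includes the critical power of $p_{n+1}$. It does not
decide the case $\beta=1/2$ with slowly growing $\omega_n$. Likewise, we do not
know whether $d_n=O(p_{n+1}^{-1})$ forces some absolutely continuous spectrum. The
necessity of \eqref{eq:div} is proved here for dyadic periods, which is all that
Corollary~\ref{cor:class} requires.
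\end{remark}

\begin{remark}[The singular subspace]
Theorem~\ref{thm:ap} makes no assertion about $\Hac^\perp$. It would be
interesting to know whether $Q_H(t)\psi\to0$ for $\psi\in H^1\cap\Hac^\perp$ and
every almost periodic potential. In examples (i) and (ii) we prove this only along
a sequence of times.
\end{remark}

\end{document}
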